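# Optimal distortion for doubling metric spaces in bounded dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $K$-doubling metric space. We prove that for $0<\varepsilon\le 1/2$ the snowflake $(X,d^{1-\varepsilon})$ embeds into $\mathbb R^{O(\log K)}$ with distortion $O_K(\varepsilon^{-1/2})$. If $X$ is finite, then $X$ itself embeds into $\mathbb R^{O(\log K)}$ with distortion $O_K(\sqrt{\log|X|})$. Both rates are optimal, even for embeddings into Hilbert space, and the implied constants are polynomial in $\log K$. The first result answers a question of Naor and Neiman and two questions of Ryoo.

## 1. Introduction

A metric space is *$K$-doubling* ($K\ge2$) if every closed ball can be covered by $K$ closed balls of half its radius. The *distortion* of an injective map $F$ is $\operatorname{Lip}(F)\operatorname{Lip}(F^{-1})$.

### Previous results

**Snowflakes.** Assouad [As] proved that $(X,d^{1-\varepsilon})$ embeds bi-Lipschitzly into a Euclidean space whose dimension depends on $K$ and $\varepsilon$. In Hilbert space the distortion can be taken to be $O_K(\varepsilon^{-1/2})$, and this rate is sharp [LMN, NN].

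Naor and Neiman [NN] made the dimension independent of $\varepsilon$. For $0<\delta\le1$ they obtained dimension $O(\delta^{-1}\log K)$ and distortion $O((\varepsilon^{-1}\log K)^{1+\delta})$. They asked whether the sharp rate can be attained with an image whose doubling constant depends only on $K$ [NN, Question 2].

Tao [T] attained the sharp rate in bounded dimension for the Heisenberg group, and Ryoo [R1] did so for all Carnot groups. Ryoo asked whether it can be attained for every doubling space, in dimension $O_K(1)$ or even $O(\log K)$ [R1, Questions 1.1 and 1.2].

**Finite spaces.** A finite doubling space embeds into Hilbert space with distortion $O_K(\sqrt{\log|X|})$, and this is sharp [GKL]; see also [KLMN]. In bounded dimension, Abraham, Bartal and Neiman [ABN] obtained distortion $O(\log^{1+\delta}|X|)$ in dimension $O(\delta^{-1}\log K)$. The tradeoff of Chan, Gupta and Talwar [CGT] reaches distortion $O_K(\sqrt{\log|X|})$ only in dimension of order $\log|X|$. Neiman [Ne] obtained optimal distortion in bounded dimension for the Laakso graphs.

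**Logarithmic losses.** A map is *$\gamma$-almost bi-Lipschitz* if it is Lipschitz and, for some $c>0$,
$$|F(x)-F(y)|\ge c\,d(x,y)\,(1+|\log d(x,y)|)^{-\gamma}.$$
Fukano [Fu] recently constructed such maps from every doubling space into a Euclidean space for every $\gamma>1$. His dimension bound tends to infinity as $\gamma\downarrow1$.

To my knowledge these are the best known results. For general doubling spaces in bounded dimension, all three have exponent greater than $1$. We obtain the optimal exponent in each.

### New results

Throughout, $X$ is $K$-doubling and
$$N=105\lceil 2\log_2K\rceil,\qquad \Lambda=(1+\log_2K)^{C},$$
where $C$ is an absolute constant.

**Theorem 1.** *For $0<\varepsilon\le1/2$, the space $(X,d^{1-\varepsilon})$ embeds into $\mathbb R^N$ with distortion at most $\Lambda/\sqrt\varepsilon$.*

This answers the three questions above affirmatively. The order of the dimension is optimal as well, since $\ell_\infty^m$ is $2^m$-doubling.

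**Theorem 2.** *If $2\le|X|<\infty$, then $X$ embeds into $\mathbb R^N$ with distortion at most $\Lambda\sqrt{\log|X|}$.*

For example, the balls of radius $R\ge2$ in a finitely generated group of polynomial growth embed into one fixed Euclidean space with distortion $O(\sqrt{\log R})$. By [R2] this is sharp unless the group is virtually abelian.

Theorem 1 is the case $w(s)=s^{-\varepsilon}$ of the following result.

**Theorem 3.** *Let $w:(0,\infty)\to(0,\infty)$ satisfy*
$$w(s)/w(s')\le\max(s/s',s'/s)^{1/2}\qquad(s,s'>0),\tag{1}$$
*and suppose that $\int_1^\infty w(s)^2\,ds/s<\infty$. Then there is $F:X\to\mathbb R^N$ such that, whenever $\rho=d(x,y)>0$,*
$$\rho\,w(\rho)\le|F(x)-F(y)|\le\Lambda\,\rho\Big(\int_\rho^\infty w(s)^2\,\frac{ds}{s}\Big)^{1/2}.$$

Taking $w(s)=(2\gamma+|\log s|)^{-\gamma}$ gives a $\gamma$-almost bi-Lipschitz embedding into $\mathbb R^N$ for every $\gamma>1/2$. For the discrete Heisenberg group, $\gamma=1/2$ is impossible even in Hilbert space [LN].

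The exponent $C$ in our proof is large, and we do not claim that the dependence of the distortion on $K$ is optimal.

### Method

We use the key idea of [T]. The embedding is built from coarse scales to fine scales, and each new oscillation is made orthogonal to the derivative of the map built so far. Squared Lipschitz constants then add.

On a general doubling space there is no derivative, and the difference quotients of a map on a tiny ball may span the whole target. We can make the new oscillation orthogonal only to the best approximating subspace of these quotients. If $\alpha$ is the approximation error and $\lambda$ is the size of the oscillation, this leaves a cross term of order $\alpha\lambda$.

The new ingredients are a potential $\Psi$, which dominates the squared local Lipschitz constant, and a correction built from optimal transport maps, which lowers $\Psi$ by a multiple of $\alpha^2$. Together they give
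$$\Psi_{\rm new}\le\Psi_{\rm old}-c_K\alpha^2+C_K\lambda^2 .$$
This inequality replaces the Nash–Moser iteration of [T].

The use of the local lemma on nets follows [ABN, NN], and Ryoo [R1] used that lemma to construct normal fields. For Theorem 2 we charge a scale only where the cardinality of balls grows, an idea from measured descent [KLMN].

## 2. Conventions and two tools

Until Section 7, $X$ is finite, has at least two points, and is $2^k$-doubling for an integer $k\ge1$. Put
$$n=35k,\qquad N=3n.$$
A ball of radius $R$ can be covered by at most $(2R/s)^k$ balls of radius $s\le R$. An *$s$-net* is a maximal subset whose pairwise distances exceed $s$.

Fix $L=(2k)^{C_0}$, where the absolute constant $C_0$ is large enough that $L\ge N$ and Lemmas 4 and 5 hold. In particular $L\ge105$. The other parameters are
$$\tau=L^{-3},\qquad t=L^{-22},\qquad \eta=L^{-25},\qquad A=L^{520}.$$

We use the Lovász local lemma [AS] in the following form. Consider finitely many events, each determined by some members of a family of independent random variables. Suppose that each event has probability at most $p$ and shares variables with at most $D$ events, itself included. If $epD\le1$, then with positive probability none of the events occurs.

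**Lemma 4.** *For every $r>0$ there are a finite indexed family $\mathcal U$ of nonempty subsets of $X$ of diameter at most $r$, and functions $\varphi_U:X\to[0,1]$, such that:*

- *$\varphi_U$ is $(L/r)$-Lipschitz and vanishes outside $U$;*
- *every point lies in at most $L$ members of $\mathcal U$;*
- *for every $x$ there is $U$ with $\varphi_U(x)=1$.*

*Proof.* We use the random partition $P$ of [NN, Lemma 2.2]. It is formed by successively removing balls with fixed centres and independent radii in $[r/4,r/2]$. For $0<\beta<1/40$ and $y\in X$, the cell $P(y)$ containing $y$ satisfies
$$\Pr[B(y,\beta r)\subset P(y)]\ge 2^{-64k\beta}.$$

Take $\beta=1/(64k)$ and $m=\lceil k\log_2(1024k)\rceil+2$ independent copies of $P$. For $y$ in a $(\beta r/2)$-net, consider the event that no copy has a cell containing $B(y,\beta r)$. It has probability at most $2^{-m}$ and depends only on the radii at centres within distance $r$ of $y$. At most $(16/\beta)^k=(1024k)^k$ net points lie within $2r$ of $y$. By the local lemma, all these events can be avoided.

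Let $\mathcal U$ consist of the cells of the resulting $m$ partitions. Every ball $B(x,\beta r/2)$ lies in some member of $\mathcal U$. Set $\varphi_U(x)=\min\{1,\,2d(x,X\setminus U)/(\beta r)\}$, with $\varphi_X=1$. ∎

**Lemma 5.** *Let $Z\subset\mathbb R^N$ be a nonempty set covered by at most $Q$ closed balls of radius $s$. There is a smooth map $g:\mathbb R^N\to\mathbb R^N$ with symmetric derivative such that*
$$|g|\le2s,\qquad 0\le Dg\le LI,\qquad \|Dg(z)-Dg(z')\|\le L|z-z'|/s$$
*everywhere, and $\det Dg\ge1/Q$ on $Z$.*

*Proof.* By scaling, assume $s=1$. Let $\Omega$ be the union of the concentric open balls of radius $2$, and let $B$ be the open ball of radius $2$ about the origin.

By Brenier's theorem, there is a convex function $\psi$ whose gradient pushes normalized Lebesgue measure on $\Omega$ to normalized Lebesgue measure on $B$. By McCann's Jacobian equation, the absolutely continuous part of its Hessian satisfies
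$$\det D^2_{ac}\psi=|B|/|\Omega|\ge1/Q\quad\text{a.e. on }\Omega.$$
See [Br], [Mc], or [V, Theorems 2.12 and 4.8].

Replace $\psi$ by the supremum of its tangent affine functions at those points of $\Omega$ where $\nabla\psi$ exists and lies in $B$. These points are dense in $\Omega$, so $\psi$ is unchanged on $\Omega$. It is now convex and $2$-Lipschitz on all of $\mathbb R^N$.

Let $\kappa$ be the probability density on $[-1/N,1/N]^N$ that is a product of rescaled copies of one fixed smooth bump function. Its first and second derivatives in unit directions have $L^1$ norm $O(N^3)$. Hence $g=\kappa*\nabla\psi$ has the first three properties.

The distributional Hessian of $\psi$ is a positive semidefinite measure, so $Dg\ge\kappa*D^2_{ac}\psi$. If $z\in Z$, then $z-\operatorname{supp}\kappa\subset\Omega$. Since $\det^{1/N}$ is monotone and concave on positive semidefinite matrices, Jensen's inequality gives $\det Dg(z)\ge1/Q$. ∎

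## 3. The potential

Let $E\subset\mathbb R^N$ be finite and nonempty. Define its *width* by
$$a(E)=\min_{\dim V=n-1}\ \max_{v\in E}\operatorname{dist}(v,V),$$
where $V$ ranges over linear subspaces. Put $\Gamma_0(E)=1$ and
$$\Gamma_q(E)=\max_{v_1,\dots,v_q\in E}\det\big(\langle v_i,v_l\rangle\big)_{i,l\le q}.$$
Thus $\Gamma_q(E)$ is the largest squared volume of a parallelepiped spanned by $q$ vectors of $E$.

Call $b\in[0,\infty)^n$ *admissible for $E$* if $\Gamma_q(E)\le b_1\cdots b_q$ for $1\le q\le n$. Define
$$\Psi(E)=\min\{b_1+\dots+b_n:\ b\text{ is admissible for }E\}.$$
The minimum exists by compactness. The quantities $a$, $\Gamma_q$ and $\Psi$ are monotone under inclusion, and
$$\max_{v\in E}|v|^2\le\Psi(E).\tag{2}$$

For a positive semidefinite matrix $H$, let $\Delta(H)$ be the product of its $n$ smallest eigenvalues. It is monotone in $H$. It is also the smallest eigenvalue of $\bigwedge^nH$. Hence, for positive definite $S$,
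$$\Delta(S^{-1}HS^{-1})\ge\Delta(H)\,\Delta(S^{-2}).\tag{3}$$

**Lemma 6.**

(a) *If $E=\{v_i\}$ and $E'=\{v_i'\}$ have a common index set and $|\langle v_i',v_l'\rangle-\langle v_i,v_l\rangle|\le\theta$ for all $i,l$, then $\Psi(E')\le\Psi(E)+n^3\theta$.*

(b) *If $H$ is symmetric and $0\le H\le I$, then*
$$\Psi((I-H)E)\le\Psi(E)-n\big(\Gamma_n(E)\Delta(H)\big)^{1/n}.$$

(c) *If $E'\subset E$ and $a(E')\le a(E)/(2n)$, then $\Psi(E')\le\Psi(E)-a(E)^2/2$.*

(d) *If $a(E)>0$, there is a symmetric matrix $S\ge a(E)I$ such that $|S^{-1}v|\le1$ for all $v\in E$ and $\Delta(S^{-2})\ge(n^n\Gamma_n(E))^{-1}$.*

*Proof.* Let $b$ be a minimizer for $E$.

(a) Let $M,M'$ be the Gram matrices of corresponding $q$-tuples, where $q\le n$. Then $M'\le M+n\theta I$. Expanding in principal minors gives
$$\det M'\le\sum_{l=0}^q\binom ql(n\theta)^l\,\Gamma_{q-l}(E)\le\sum_{l=0}^q(n^2\theta)^l\,b_1\cdots b_{q-l}\le\prod_{i=1}^q(b_i+n^2\theta).$$
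So $(b_i+n^2\theta)_i$ is admissible for $E'$.

(b) Let $h_1\le\dots\le h_N$ be the eigenvalues of $H$. The map $I-H$ multiplies $q$-dimensional volumes by at most $\prod_{i\le q}(1-h_i)$. So $((1-h_i)^2b_i)_{i\le n}$ is admissible for $(I-H)E$. By the arithmetic–geometric mean inequality, the sum decreases by at least
$$\sum_{i\le n}b_ih_i\ge n\big(\Gamma_n(E)\Delta(H)\big)^{1/n}.$$

(c) We may assume $a:=a(E)>0$. For $q\le n$, some vector of $E$ has distance at least $a$ from the span of any given $q-1$ vectors. Hence $\Gamma_q(E)\ge a^2\Gamma_{q-1}(E)>0$, and all $b_i$ are positive.

We claim that $\min_ib_i\ge a^2$. Let $q$ be the first index at which the minimum is attained. If $q=1$, then $b_1\ge\Gamma_1(E)\ge a^2$. If $q>1$, then $b_{q-1}>b_q$. In that case $b_1\cdots b_{q-1}=\Gamma_{q-1}(E)$, since otherwise we could slightly decrease $b_{q-1}$, keep $b_{q-1}b_q$ fixed, and lower the sum. Thus $b_q\ge\Gamma_q(E)/\Gamma_{q-1}(E)\ge a^2$, which proves the claim.

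Now take $v_1,\dots,v_n\in E'$. Their projections onto a subspace attaining $a(E')$ satisfy a linear relation with coefficients $c_i$, normalized so that $\max_i|c_i|=1$. Then $|\sum c_iv_i|\le n\,a(E')\le a/2$. So one of the $v_i$ is within $a/2$ of the span of the others, and
$$\Gamma_n(E')\le(a^2/4)\,\Gamma_{n-1}(E').$$
Therefore $(b_1,\dots,b_{n-1},a^2/4)$ is admissible for $E'$. Since $b_n\ge a^2$, (c) follows.

(d) Choose $v_1,\dots,v_n\in E$ successively, with $v_q$ at maximal distance $\sigma_q$ from the span of its predecessors. Then $\sigma_1\ge\dots\ge\sigma_n\ge a(E)$ and $\prod_q\sigma_q^2\le\Gamma_n(E)$.

Apply Gram–Schmidt to these vectors and extend the result to an orthonormal basis of $\mathbb R^N$. In this basis put
$$S=\sqrt n\,\operatorname{diag}(\sigma_1,\dots,\sigma_{n-1},\sigma_n,\dots,\sigma_n).$$
For $v\in E$ and $q<n$, the $q$th coordinate of $v$ has absolute value at most $\sigma_q$. The remaining coordinates together have norm at most $\sigma_n$. So $|S^{-1}v|\le1$, and the other two properties are immediate. ∎

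## 4. One step of the construction

For $F:X\to\mathbb R^N$ and $Y\subset X$, define the set of *slopes*
$$\operatorname{Sl}(F,Y)=\{0\}\cup\Big\{\frac{F(y)-F(z)}{d(y,z)}:\ y,z\in Y,\ y\ne z\Big\}.$$

Fix $F$, a scale $r>0$, and a family $\mathcal U$ from Lemma 4. Write
$$E_x=\operatorname{Sl}(F,B(x,8r)),\qquad\alpha(x)=a(E_x).$$
For $U\in\mathcal U$ write
$$U^+=\{z:d(z,U)\le r\},\qquad E_U=\operatorname{Sl}(F,U^+),\qquad a_U=a(E_U),$$
and let $V_U$ be an $(n-1)$-dimensional subspace attaining $a_U$. If $U$ meets $B(x,r)$, then $x\in U^+\subset B(x,3r)$, and so
$$E_U\subset E_x,\qquad a_U\le\alpha(x).\tag{4}$$

**Proposition 7.** *There is a map $G:X\to\mathbb R^N$ with the following property. Choose any vectors $\zeta_U\in V_U^\perp$, and put*
$$F'=F+G+r\sum_U\varphi_U\zeta_U.$$
*Let $x\in X$, and suppose that $|\zeta_U|\le\lambda$ whenever $U$ meets $B(x,r)$. Then*
$$|F'(x)-F(x)|\le r\big(\alpha(x)/2+L\lambda\big),\tag{5}$$
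$$\operatorname{Lip}\big((F'-F)|_{B(x,r)}\big)\le\alpha(x)+2L^2\lambda,\tag{6}$$
$$\Psi\big(\operatorname{Sl}(F',B(x,t^2r))\big)\le\Psi(E_x)-L^{-19}\alpha(x)^2+L^{29}\lambda^2.\tag{7}$$

*Proof.* Dividing both $d$ and $F$ by $r$, we may assume $r=1$.

**Definition of $G$.** Suppose $a_U>0$. Let $S_U$ be the matrix given by Lemma 6(d) for $E_U$. Then $f_U=S_U^{-1}F$ is $1$-Lipschitz on $U^+$, and $\|S_U^{-1}\|\le1/a_U$.

The set $U$ is covered by at most $Q=(2/t)^k$ balls of radius $t$ with centres in $U^+$. So $f_U(U)$ is covered by at most $Q$ Euclidean balls of radius $t$. Let $g_U$ be given by Lemma 5 with $Z=f_U(U)$ and $s=t$. Define
$$G=-\tau\sum_{U:\,a_U>0}a_U^2\,\varphi_U\,S_U^{-1}(g_U\circ f_U).$$
Below, sums involving $S_U$ are restricted to $a_U>0$. Fix $x$ and write $\alpha=\alpha(x)$.

**Proof of (5) and (6).** By (4), $|G(x)|\le2\tau Lt\alpha\le\alpha/2$. This gives (5).

Each map $\varphi_U\cdot(g_U\circ f_U)$ is $2L$-Lipschitz on $X$. Indeed, its slope on a pair of points of $U$ has norm at most $2Lt+L$, and its slope on any other pair has norm at most $2Lt$. At most $2L$ sets contribute to a given pair. Hence on $B(x,1)$ the map $G$ has Lipschitz constant at most $4\tau L^2\alpha\le\alpha$, and $\sum\varphi_U\zeta_U$ has Lipschitz constant at most $2L^2\lambda$. This gives (6).

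**Linearization.** Let $E=\operatorname{Sl}(F,B(x,t^2))$. If $U$ meets $B(x,t^2)$, then $B(x,t^2)\subset U^+$, so $E\subset E_U$. Put
$$H=\tau\sum_U\varphi_U(x)\,a_U^2\,S_U^{-1}Dg_U(f_U(x))S_U^{-1}.$$
Then $0\le H\le\tau L^2I\le I$, and
$$|Hv|\le\tau L^2\alpha\le\alpha\qquad(v\in E).\tag{8}$$

Take distinct $y,z\in B(x,t^2)$, and let $v$ and $v'$ be the slopes of $F$ and $F'$ on this pair. Define $R_U$ by
$$\frac{\varphi_U(y)g_U(f_U(y))-\varphi_U(z)g_U(f_U(z))}{d(y,z)}=\varphi_U(x)Dg_U(f_U(x))S_U^{-1}v+R_U.$$
The remainder $R_U$ vanishes unless $U$ contains one of $x,y,z$, so at most $3L$ remainders are nonzero. Omitting the subscript $U$, we have
$$\begin{aligned}d(y,z)R={}&(\varphi(y)-\varphi(z))\,g(f(y))+(\varphi(z)-\varphi(x))\big(g(f(y))-g(f(z))\big)\\&+\varphi(x)\big[g(f(y))-g(f(z))-Dg(f(x))(f(y)-f(z))\big].\end{aligned}$$
If $U$ contains one of $x,y,z$, the segment from $f(y)$ to $f(z)$ stays within $t^2$ of $f(x)$. Therefore
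$$|R_U|\le2Lt+L^2t^2+Lt\le4Lt.$$

We now have $v'=(I-H)v+e$, where
$$e=-\tau\sum_Ua_U^2S_U^{-1}R_U+\sum_U\frac{\varphi_U(y)-\varphi_U(z)}{d(y,z)}\,\zeta_U.$$
For every $v_0\in E$ and every contributing $U$, we have $|S_U^{-1}v_0|\le1$ in the first sum. In the second sum we have $|\langle v_0,\zeta_U\rangle|\le a_U\lambda$, because $\zeta_U\perp V_U$. Since $12\tau L^2\le1$, it follows that
$$|e|\le\delta,\qquad|\langle v_0,e\rangle|\le\alpha\delta,\qquad\text{where }\delta=t\alpha+2L^2\lambda.$$

By (8), $|\langle(I-H)v_0,e\rangle|\le2\alpha\delta$. So the inner product of any two new slopes differs by at most $4\alpha\delta+\delta^2$ from the inner product of the corresponding vectors $(I-H)v$. With $\omega=2L^2\lambda$,
$$4\alpha\delta+\delta^2\le5t\alpha^2+4\alpha\omega+2\omega^2\le9t\alpha^2+2\omega^2/t.$$
Since $n^3\le L^3/27$, Lemma 6(a) gives
$$\Psi\big(\operatorname{Sl}(F',B(x,t^2))\big)\le\Psi((I-H)E)+L^{-19}\alpha^2+L^{29}\lambda^2.\tag{9}$$

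**The decrease of the potential.** We show that
$$\Psi((I-H)E)\le\Psi(E_x)-L^{-18}\alpha^2.\tag{10}$$
Choose $U$ with $\varphi_U(x)=1$. Then $E\subset E_U\subset E_x$.

If $a_U\le\alpha/(2n)$, then Lemma 6(b) and (c) give
$$\Psi((I-H)E)\le\Psi(E)\le\Psi(E_x)-\alpha^2/2.$$

Otherwise $a_U>0$ and $a_U\ge\alpha/L$. Put $M=Dg_U(f_U(x))$. Since $\det M\ge1/Q$, $\|M\|\le L$ and $N-n=2n$, we have
$$\Delta(M)^{1/n}\ge L^{-2}Q^{-1/n}=L^{-2}(t/2)^{1/35}\ge L^{-2}t^{1/2}=L^{-13}.$$
Also $H\ge\tau a_U^2S_U^{-1}MS_U^{-1}$. By (3) and Lemma 6(d),
$$n\big(\Gamma_n(E_x)\Delta(H)\big)^{1/n}\ge\tau a_U^2L^{-13}\Big(\frac{\Gamma_n(E_x)}{\Gamma_n(E_U)}\Big)^{1/n}\ge L^{-18}\alpha^2.$$
Now apply Lemma 6(b) to $E_x$ and use $(I-H)E\subset(I-H)E_x$. This proves (10) in both cases. Together, (9) and (10) give (7). ∎

## 5. The iteration

Let $w$ satisfy (1). No integrability is assumed in Sections 5 and 6. Put $r_j=A^{-j}$ and $w_j=w(r_j)$, so that $w_{j+1}\le\sqrt A\,w_j$. Choose integers $j_0<j_1$ such that $r_{j_0}\ge\operatorname{diam}X$ and $8r_{j_1}$ is less than every nonzero distance in $X$.

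For $x\in X$ let
$$J(x)=\{j\in\mathbb Z:\ |B(x,r_{j-2})|\ge2|B(x,r_j)|\}.$$
Considering even and odd $j$ separately shows that
$$|J(x)|\le2\log_2|X|.\tag{11}$$

Start with $F_{j_0}=0$. Given $F_j$, write
$$\alpha_j(x)=a\big(\operatorname{Sl}(F_j,B(x,8r_j))\big),\qquad\Psi_j(x)=\Psi\big(\operatorname{Sl}(F_j,B(x,8r_j))\big).$$
The size of the next oscillation is governed by a slowly varying majorant of $w_j$ and $\alpha_j$:
$$u_j(x)=w_j+\max_{y\in X}\frac{\alpha_j(y)}{(1+d(x,y)/r_j)^{1/8}}.$$
By the definition and the triangle inequality,
$$w_j+\alpha_j(x)\le u_j(x),\qquad u_j(y)\le(1+d(x,y)/r_j)^{1/8}u_j(x).\tag{12}$$

Apply Section 4 to $F_j$ at scale $r_j$. Call $U$ *active* if $j\in J(z)$ for every $z\in U^+$. For inactive $U$ set $\zeta_U=0$. For active $U$ set
$$\zeta_U=\eta\,u_U\,\xi_U,\qquad u_U=\min_{z\in U^+}u_j(z),$$
where $\xi_U$ lies in the unit ball of $V_U^\perp$ and is chosen by Lemma 8 below. Let $F_{j+1}$ be the map $F'$ of Proposition 7. Do this for $j=j_0,\dots,j_1$, and from now on let $F=F_{j_1+1}$.

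### Choosing the oscillation

Fix $j$, write $r=r_j$, and take an $(r/A)$-net $\mathcal N$. Consider all pairs $\{p,p'\}\subset\mathcal N$ with
$$7r<d(p,p')\le9Ar.$$
Label each pair so that $|B(p,3r)|\le|B(p',3r)|$. For each pair choose $U$ with $\varphi_U(p)=1$, and choose $U'\ni p'$. The space $(V_U+V_{U'})^\perp$ has dimension at least $n+2$. Let $\Pi$ be the orthogonal projection onto an $n$-dimensional subspace of it.

**Lemma 8.** *The vectors $\xi_U$ can be chosen so that, for every such pair,*
$$|\Pi(F_{j+1}(p)-F_{j+1}(p'))|\ge A^{-1/4}\,r\,u_j(p).\tag{13}$$

*Proof.* Choose these vectors independently and uniformly from their unit balls. The map $G$ and the projections $\Pi$ do not depend on them. Fix a pair $p,p'$ and its set $U$.

First we check that $U$ is active. If $z\in U^+$, then $d(z,p)\le2r$, so $B(z,r)\subset B(p,3r)$. The disjoint balls $B(p,3r)$ and $B(p',3r)$ both lie in $B(z,A^2r)$. Hence $j\in J(z)$. By (12) we also have $u_U\ge u_j(p)/2$.

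Condition on all variables other than $\xi_U$. Since $p'\notin U$, the vector in (13) is a constant plus $\eta ru_U\Pi\xi_U$.

The space $V_U^\perp$ has dimension $2n+1$ and contains the range of $\Pi$. Write $\mathbb B^m$ for the unit ball of $\mathbb R^m$. The probability that $\Pi\xi_U$ lies in a given ball of radius $s$ is at most
$$s^n\,\frac{|\mathbb B^n|\,|\mathbb B^{n+1}|}{|\mathbb B^{2n+1}|}\le(4s)^n,$$
because $\mathbb B^n\times\mathbb B^{n+1}\subset\sqrt2\,\mathbb B^{2n+1}$. So (13) fails with probability at most
$$(8A^{-1/4}/\eta)^n\le A^{-n/5}=A^{-7k}.$$

This event depends only on the variables of sets containing $p$ or $p'$. Any pair whose event shares one of these variables lies in $B(p,19Ar)$. That ball contains at most $(76A^2)^k\le A^{3k}$ points of $\mathcal N$, and hence at most $A^{6k}$ pairs. Since $eA^{-k}\le1$, the local lemma applies. ∎

### Basic estimates

At stage $j$, Proposition 7 applies at $x$ with $\lambda=\eta u_j(x)$. If $j\notin J(x)$, then no active set meets $B(x,r_j)$, so it applies with $\lambda=0$. Since $8r_{j+1}\le t^2r_j$, we obtain
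$$|F_{j+1}(x)-F_j(x)|\le r_ju_j(x),\tag{14}$$
$$\operatorname{Lip}\big((F_{j+1}-F_j)|_{B(x,r_j)}\big)\le\alpha_j(x)+u_j(x)/2,\tag{15}$$
$$\Psi_{j+1}(x)\le\Psi_j(x)-L^{-19}\alpha_j(x)^2+L^{-21}u_j(x)^2\,\mathbf 1_{j\in J(x)}.\tag{16}$$

We also have the recursion
$$u_{j+1}(x)\le w_{j+1}+2\alpha_j(x)+u_j(x)/2.\tag{17}$$
To prove it, first let $d(x,y)\le r_j/2$. Then $B(y,8r_{j+1})\subset B(x,r_j)$, so (15) gives
$$\alpha_{j+1}(y)\le2\alpha_j(x)+u_j(x)/2.$$
Taking $x=y$ shows in particular that $\alpha_{j+1}\le3u_j$ everywhere. If instead $s=d(x,y)/r_j>1/2$, then (12) gives
$$\frac{\alpha_{j+1}(y)}{(1+As)^{1/8}}\le3\Big(\frac{1+s}{1+As}\Big)^{1/8}u_j(x)\le3(3/A)^{1/8}u_j(x)\le u_j(x)/2.$$
This proves (17).

By (12) and (17), $u_{j+1}\le2\sqrt A\,u_j$. Summing (14) as a geometric series therefore gives
$$|F(x)-F_j(x)|\le2r_ju_j(x),\qquad|F(x)-F_{j+1}(x)|\le4A^{-1/2}r_ju_j(x).\tag{18}$$

## 6. The lower and upper bounds

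**Lemma 9.** *If $\rho=d(x,y)>0$, then $|F(x)-F(y)|\ge A^{-2}\rho\,w(\rho)$.*

*Proof.* Choose $j$ with $8r_j<\rho\le8r_{j-1}$. Then $j_0<j\le j_1$. Write $r=r_j$, and take points $p,p'$ of the net used at stage $j$ within $r/A$ of $x,y$ respectively. They form one of the pairs in Lemma 8. After interchanging $x$ and $y$ if necessary, they are labelled as in that lemma. Let $U,U',\Pi$ be the associated objects.

Both $x$ and $p$ lie in $U^+$, and $\Pi$ annihilates $V_U$. By (4), (12) and (15),
$$|\Pi(F_{j+1}(x)-F_{j+1}(p))|\le\frac rA\Big(a_U+\alpha_j(p)+\frac{u_j(p)}2\Big)\le\frac{3r}{A}\,u_j(p).$$
The same estimate holds for $y,p',U'$ in place of $x,p,U$.

By (12), the values of $u_j$ at $x,y,p,p'$ are all at most $(10A)^{1/8}u_j(p)\le2A^{1/8}u_j(p)$. Combining these estimates with (13) and (18), we get
$$|F(x)-F(y)|\ge\big(A^{-1/4}-28A^{-3/8}\big)\,r\,u_j(p)\ge\tfrac12A^{-1/4}r_jw_j.$$
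Finally, (1) gives $r_jw_j\ge(8A)^{-3/2}\rho\,w(\rho)$, and the lemma follows. ∎

For the upper bound put
$$\bar w_j=\sum_{i=j_0}^j2^{i-j}w_i,\qquad W_j(x)=\sum_{\substack{j_0\le i<j\\ i\in J(x)}}\bar w_i^{\,2}.$$

**Lemma 10.** *If $\rho=d(x,y)$ satisfies $8r_{j+1}<\rho\le8r_j$, then*
$$|F(x)-F(y)|\le2A\rho\big(\bar w_j+W_j(x)^{1/2}\big).$$

*Proof.* Here $j_0\le j<j_1$. We omit the argument $x$, and all sums start at $j_0$. Since $u_{j_0}=w_{j_0}$, iterating (17) gives
$$u_i\le\bar w_i+z_i,\qquad z_i=2\sum_{l<i}2^{l+1-i}\alpha_l.$$
By Young's convolution inequality,
$$\sum_{i\le j}z_i^2\le16\sum_{i<j}\alpha_i^2.$$

Sum (16) over the stages before $j$, using $\Psi_{j_0}=0$. This gives
$$\Psi_j+L^{-19}\sum_{i<j}\alpha_i^2\le2L^{-21}W_j+32L^{-21}\sum_{i<j}\alpha_i^2.$$
The last term is at most half of the second term on the left. Hence
$$\Psi_j\le W_j,\qquad\sum_{i<j}\alpha_i^2\le4L^{-2}W_j.$$
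In particular $z_j^2\le W_j$, so $u_j\le\bar w_j+W_j^{1/2}$.

By (2), $|F_j(x)-F_j(y)|\le\rho\,W_j^{1/2}$. By (12), $u_j(y)\le2u_j(x)$. So (18) gives
$$|F(x)-F(y)|\le\rho\,W_j^{1/2}+6r_ju_j(x).$$
Since $6r_j\le A\rho$, the lemma follows. ∎

## 7. Proofs of the theorems

Let $X$ now be an arbitrary $K$-doubling space. Every subset of $X$ is $K^2$-doubling, so Sections 2–6 apply to every finite subset with $k=\lceil2\log_2K\rceil$. The dimension is $N=105k$, and $A$ is bounded by an absolute power of $1+\log_2K$.

**Proof of Theorem 2.** Take $w\equiv1$. Then $\bar w_j\le2$, and (11) gives $W_j(x)\le8\log_2|X|$. By Lemmas 9 and 10, the map $F$ has distortion $O(A^3\sqrt{\log|X|})$. ∎

**Proof of Theorem 3.** First suppose that $X$ is finite. Let $8r_{j+1}<\rho=d(x,y)\le8r_j$. By Young's inequality,
$$\bar w_j^{\,2}+W_j(x)\le\sum_{i=j_0}^j\bar w_i^{\,2}\le4\sum_{i=j_0}^jw_i^2.$$
The intervals $[8r_i,16r_i]$ with $i\le j$ are disjoint and lie in $[\rho,\infty)$. On the $i$th interval, (1) gives $w(s)^2\ge w_i^2/16$. Hence
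$$\sum_{i=j_0}^jw_i^2\le\frac{16}{\log2}\int_\rho^\infty w(s)^2\,\frac{ds}s.$$
By Lemmas 9 and 10, the map $A^2F$ satisfies the theorem with $\Lambda=O(A^3)$.

For general $X$, fix $x_0\in X$. For each finite subset containing $x_0$, translate the map just constructed so that it vanishes at $x_0$. The upper bound confines the value at each $x$ to a compact ball that does not depend on the subset. The required inequalities are closed conditions, and any finitely many of them can be satisfied together. Tychonoff's theorem gives a map on $X$ that satisfies all of them. ∎

**Proof of Theorem 1.** For $0<\varepsilon\le1/2$, the weight $w(s)=s^{-\varepsilon}$ satisfies (1), and $\int_\rho^\infty w(s)^2\,ds/s=\rho^{-2\varepsilon}/(2\varepsilon)$. Theorem 3 gives
$$d(x,y)^{1-\varepsilon}\le|F(x)-F(y)|\le\frac{\Lambda}{\sqrt{2\varepsilon}}\,d(x,y)^{1-\varepsilon}$$
for all $x,y\in X$. ∎

## References

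[ABN] I. Abraham, Y. Bartal, O. Neiman, *Embedding metric spaces in their intrinsic dimension*, SODA 2008.

[AS] N. Alon, J. Spencer, *The Probabilistic Method*, Wiley, Chapter 5.

[As] P. Assouad, *Plongements lipschitziens dans $\mathbb R^n$*, Bull. Soc. Math. France 111 (1983).

[Br] Y. Brenier, *Polar factorization and monotone rearrangement of vector-valued functions*, Comm. Pure Appl. Math. 44 (1991).

[CGT] T.-H. H. Chan, A. Gupta, K. Talwar, *Ultra-low-dimensional embeddings for doubling metrics*, J. ACM 57 (2010).

[Fu] R. Fukano, *Almost homogeneity characterizes almost bi-Lipschitz Euclidean embeddability*, arXiv:2610.40601.

[GKL] A. Gupta, R. Krauthgamer, J. R. Lee, *Bounded geometries, fractals, and low-distortion embeddings*, FOCS 2003.

[KLMN] R. Krauthgamer, J. R. Lee, M. Mendel, A. Naor, *Measured descent: a new embedding method for finite metrics*, Geom. Funct. Anal. 15 (2005).

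[LN] V. Lafforgue, A. Naor, *Vertical versus horizontal Poincaré inequalities on the Heisenberg group*, Israel J. Math. 203 (2014).

[LMN] J. R. Lee, M. Mendel, A. Naor, *Metric structures in $L_1$: dimension, snowflakes, and average distortion*, European J. Combin. 26 (2005).

[Mc] R. J. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).

[NN] A. Naor, O. Neiman, *Assouad's theorem with dimension independent of the snowflaking*, Rev. Mat. Iberoam. 28 (2012). Numbering as in arXiv:1012.2307.

[Ne] O. Neiman, *Low dimensional embeddings of doubling metrics*, Theory Comput. Syst. 58 (2016).

[R1] S.-Y. Ryoo, *Embedding snowflakes of Carnot groups into bounded dimensional Euclidean spaces with optimal distortion*, arXiv:2004.07441.

[R2] S.-Y. Ryoo, *Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces*, arXiv:2207.11305.

[T] T. Tao, *Embedding the Heisenberg group into a bounded dimensional Euclidean space with optimal distortion*, Rev. Mat. Iberoam. 37 (2021); arXiv:1811.09223.

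[V] C. Villani, *Topics in Optimal Transportation*, Amer. Math. Soc., 2003.
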